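\documentclass[letterpaper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{times,parskip,natbib}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{algpseudocode,algorithm}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\perm}{\mathop{\textup{Per}}}
\newcommand{\poly}{\mathop{\textup{poly}}}
\newcommand{\bigo}[1]{\mathcal{O}(#1)}
\newcommand{\at}[1]{{\scriptsize(#1)}}
\renewcommand{\thealgorithm}{\Alph{algorithm}}

\title{Exact Boson Sampling in Time $\mathcal{O}(1.94^n + mn^2)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Clifford and Clifford showed that a classical computer can solve the exact Boson Sampling problem with $n$ photons and $m$ modes in $\bigo{n2^n+mn^2}$ time. A recent algorithm of Curticapean for the permanent lowers the base from $2$ to $2-\varepsilon$, with $\varepsilon<10^{-5}$, and uses exponential memory.

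We give an exact sampler that runs in $\bigo{1.94^n+mn^2}$ time for every interferometer. We also give one that runs in $\bigo{1.9999^n+mn^2}$ time and polynomial space. Both rest on deterministic algorithms for the permanent of an arbitrary complex matrix, with the same exponential terms. The main tool is a way of ordering the rows so that every term of the Binet--Minc expansion behaves as it would under a random order, while still being counted exactly once.
\end{abstract}

\section{Introduction}

Boson Sampling was introduced by \citet{AA11} as a task that a linear optical device performs naturally and that a classical computer should find hard. When $n$ single photons enter an interferometer with $m$ modes, the probability of each output pattern is given by the permanent of an $n\times n$ matrix. The classical problem is to draw a pattern with exactly this distribution. A polynomial time solution would collapse the polynomial hierarchy, so the question is how slowly the classical cost can be made to grow.

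\citet{CC18} reduced that cost to $\bigo{n2^n+mn^2}$ time and $\bigo{m}$ additional space. The base $2$ comes from the formulae of \citet{Ryser63} and \citet{Glynn10} for the permanent, and it has only just been improved. \citet{Curticapean26} computes the permanent in $(2-10^{-40})^n\poly(n)$ operations, and a formal proof accompanying his paper certifies branching programs of size $2^{0.999994n}\poly(n)$. Combined with the sampler of Clifford and Clifford, this gives the best worst-case bound that we know of for exact Boson Sampling. Its base exceeds $1.99999$, and the method stores exponentially many values.

Our main result is the following.

\begin{thm}\label{thm:main}
For every $m\times n$ matrix with orthonormal columns, an exact Boson Sampling output can be drawn in time
\[ \bigo{1.94^n+mn^2}. \]
The permanent of any $n\times n$ complex matrix can be computed deterministically in $\bigo{1.94^n}$ arithmetic operations.
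\end{thm}

The bound holds on every run and needs no assumption on $m$ or on the interferometer. The algorithm uses exponential space. However, exponential space is not needed to pass below base $2$: Theorem~\ref{thm:space} gives time $\bigo{1.9999^n+mn^2}$ with $\bigo{m}+\poly(n)$ additional space. We know of no earlier polynomial space algorithm, for Boson Sampling or for the permanent of a general matrix, whose base is less than $2$.

Our starting point is the framework of \citet{Curticapean26}. He writes the permanent as a signed sum over partitions of the rows into \emph{stars}, each attached to one column. Small stars are built in order of their first rows, as in \citet{Koivisto09}. Rows of large stars are remembered only through the number sent to each column. The cutoff between small and large depends on the partition. All of these ideas are his or Koivisto's, and we add four to them.

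First, we replace the fixed row order by a small family of orders. We split the sum so that each part has an order under which all of its terms look typical. Second, half way through the rows we stop recording how many rows each column has received and record instead how many it has still to receive. Third, we bound the cost for each cutoff by a linear function of the distribution of star sizes. A single weighted average of six such bounds then covers all partitions. Finally, we use the same orders to shorten an inclusion--exclusion sum, which gives the polynomial space algorithm.

These results are asymptotic. The hidden constants are enormous, and the number of photons that can be simulated in practice is unaffected. We also do not settle the natural next question, whether $2^{o(n)}\poly(m)$ time is possible.

\subsection*{Related work and computation of the permanent}

When $m=\theta n$, repeated output modes can be exploited. \citet{CC20} obtain an \emph{average} time, over Haar random interferometers, with base
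$(2\theta+1)^{2\theta+1}/\big((4\theta)^\theta(\theta+1)^{\theta+1}\big)$.
This is $27/16$ at $\theta=1$ and tends to $2$ as $\theta$ grows. It remains the better average-case bound for $\theta\leqslant 7$. Our worst-case bound is smaller for $\theta\geqslant8$, and in the usual regime $m\geqslant n^2$. \citet{SWE26} extend the exact sampler to other input states and circuits. With a constant fraction of the photons lost, approximate sampling takes polynomial time \citep{GJ26,Lim26}. Our problem is the lossless one.

\paragraph{Permanents:} For integer matrices, \citet{Bjorklund16} and \citet{Li26} save superpolynomial but subexponential factors over $2^n$. \citet{BKKN26} obtain an exponential saving conditional on the asymptotic rank conjecture. They too split a sum according to how its terms meet a few blocks of the ground set. The recent refutation of the Exponential Time Hypothesis \citep{OpenAI26} has led to subexponential algorithms for some dense decision problems \citep{KKN26}. As \citet{Curticapean26} notes, the standard reduction gives nothing of this kind for dense permanents. We use none of these results.

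\section{Problem specification}

Let $A=(a_{ij})$ be a complex $m\times n$ matrix with orthonormal columns, and write $[m]=\{1,\dots,m\}$. For an array $\mathbf r$ of row indices and a set $c$ of column indices, $A^c_{\mathbf r}$ is the corresponding submatrix, with rows repeated as in $\mathbf r$. An output is a non-decreasing array $\mathbf z\in[m]^n$. If $j$ occurs $s_j$ times in $\mathbf z$, the probability of $\mathbf z$ is
\[
q(\mathbf z)=\frac{\big|\perm A^{[n]}_{\mathbf z}\big|^2}{s_1!\cdots s_m!}.
\]
The task is to sample from $q$. As in \citet{CC18}, arithmetic operations on complex numbers have unit cost, and drawing from $m$ given weights costs $\bigo m$.

Logarithms are to base $2$ unless written $\ln$. For $y\in\mathbb N^n$, where $0\in\mathbb N$, we write $|y|$ for the sum of the entries. We assume that $n$ is large, since Glynn's formula deals with bounded $n$.

\section{Exact Boson Sampling Algorithms}

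We reduce sampling to the evaluation of permanents and then give two ways of evaluating them. Algorithm~A uses polynomial space. Algorithm~B is faster and proves Theorem~\ref{thm:main}. The first four lemmas are common to both.

\paragraph{Reduction to permanents:} We quote Algorithm~B of \citet{CC18}. Its proof of correctness uses only the orthonormality of the columns.

\begin{lemma}[Clifford and Clifford]\label{lem:cc}
Permute the columns of $A$ uniformly at random. For $k=1,\dots,n$ in turn, choose $r_k\in[m]$ with probability proportional to
\[
\Big|\sum_{l=1}^k a_{r_k,l}\,\perm A^{[k]\setminus\{l\}}_{r_1,\dots,r_{k-1}}\Big|^2,
\]
where the empty permanent is $1$. Then $(r_1,\dots,r_n)$, sorted, has distribution $q$.
\end{lemma}

One sample therefore costs at most $n^2$ permanents of order less than $n$, together with $\bigo{mn^2}$ further operations and $\bigo m$ further space. From now on we consider the permanent of an arbitrary $n\times n$ matrix $B=(b_{ij})$.

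We will often need a single coefficient of a polynomial that we can evaluate. Suppose the polynomial has $o(n/\log n)$ variables and degree $\poly(n)$. By Lagrange interpolation in each variable, the coefficient is a rational combination of the values at $2^{o(n)}$ integer points. The points and their multipliers can be generated one at a time in polynomial space. We refer to this simply as \emph{interpolation}.

\paragraph{Expanding into stars:} A \emph{star} is a non-empty set $I$ of rows, with weight $w(I)=\sum_j\prod_{i\in I}b_{ij}$. The Binet--Minc identity \citep{Minc79} states that
\begin{equation}\label{eq:binet}
\perm B=\sum_{\mathcal P}\prod_{I\in\mathcal P}(-1)^{|I|-1}(|I|-1)!\;w(I),
\end{equation}
where $\mathcal P$ runs over the set partitions of $[n]$. To see this, take a map $f:[n]\to[n]$. The coefficient of $\prod_i b_{i,f(i)}$ on the right is the sum of the signs of all permutations that preserve each fibre of $f$. That sum is $1$ if $f$ is injective and $0$ otherwise.

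The \emph{type} of a partition is $\lambda=(\lambda_1,\lambda_2,\dots)$, where $\lambda_t$ is the number of stars of size $t$. Put $\rho_t=t\lambda_t/n$, so that $\sum_t\rho_t=1$. Let $W_\lambda$ be the sum of $\prod_{I\in\mathcal P}w(I)$ over partitions of type $\lambda$. There are $2^{\bigo{\sqrt n}}$ types, and the signs and factorials in \eqref{eq:binet} depend only on the type. It is therefore enough to compute each $W_\lambda$, and we may use different parameters for different types.

Fix $\lambda$ and a constant cutoff $T\geqslant1$. Stars of size at most $T$ are \emph{small} and the others are \emph{large}. Write
\[
K=\sum_{t>T}\lambda_t,\qquad D=\sum_{t>T}t\lambda_t .
\]
A \emph{configuration} is a partition of $[n]$ into \emph{blocks} of two kinds. One kind is a small star $I$, with weight $w(I)$. The other is a single \emph{loose} row $i$ assigned to some column $j$, with weight $b_{ij}$. The weight of a configuration is the product of the weights of its blocks. Its \emph{load} is the vector $y\in\mathbb N^n$ that counts the loose rows assigned to each column. It \emph{fits} $\lambda$ if it has $\lambda_t$ small stars of size $t$ for each $t\leqslant T$, in which case $|y|=D$.

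Take a variable $x_t$ for each $t>T$ with $\lambda_t>0$, and set the other $x_t$ to zero. There are at most $\sqrt{2n}$ variables. Define
\[
N_0=1,\qquad N_s=\sum_{t=T+1}^{s}\binom{s-1}{t-1}x_tN_{s-t}.
\]
Thus $N_s$ enumerates the partitions of an $s$-element set into large stars, with $x_t$ marking those of size $t$. Let $N(y)$ be the coefficient of $x^\lambda=\prod_{t>T}x_t^{\lambda_t}$ in $\prod_jN_{y_j}$.

\begin{lemma}\label{lem:config}
$W_\lambda$ is the sum, over configurations that fit $\lambda$, of the weight multiplied by $N(y)$, where $y$ is the load. If $N(y)\neq0$ then $|y|=D$ and $y$ has at most $K$ non-zero entries.
\end{lemma}
\begin{proof}
In $W_\lambda$, expand the weight of each large star as a sum over columns, and regard its rows as loose rows assigned to the chosen column. A configuration arises once for every way of dividing the loose rows of each column into large stars so that there are $\lambda_t$ of size $t$ altogether. The number of ways is $N(y)$. The $K$ large stars contain $D$ rows and use at most $K$ columns.
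\end{proof}

The running times will come from the following counts.

\begin{lemma}\label{lem:count}
Let $L\geqslant0$ and $\xi,\theta>0$.
\begin{enumerate}
\item[(a)] A set of size $M$ has at most $(1+2^{-L})^M2^{Lr}$ subsets of size at most $r$.
\item[(b)] At most $\big(1+2^{-\xi}/(2^\theta-1)\big)^n2^{\xi K+\theta s}$ vectors $y\in\mathbb N^n$ have $|y|\leqslant s$ and at most $K$ non-zero entries.
\item[(c)] Increasing $s$ by $o(n)$ multiplies the number of vectors in (b) by at most $2^{o(n)}$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (a), sum $2^{L(r-|X|)}$ over all subsets $X$. For (b), sum $2^{\xi(K-k(y))+\theta(s-|y|)}$ over all $y\in\mathbb N^n$, where $k(y)$ is the number of non-zero entries. In both sums, each object being counted contributes at least $1$. For (c), each new vector is an old one plus a vector in $\mathbb N^n$ of sum $o(n)$, and there are $\binom{n+o(n)}{n}=2^{o(n)}$ of the latter.
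\end{proof}

\paragraph{Choosing the order of the rows:} Under a random order, a star of size $t$ avoids the first $un$ rows with probability about $(1-u)^t$. No single order has this effect on all configurations, and we cannot try several orders without counting some configurations twice. We solve this by recording, for each configuration, how it behaves under every order in a small family.

Let $J=2\lceil\log n\rceil$ and let $\mathcal Q$ consist of the $J^5$ smallest primes greater than $J^5$. For $p\in\mathcal Q$ and a polynomial $g$ of degree less than $2T$ over $\mathbb Z/p\mathbb Z$, define the \emph{labelling}
\[
\ell(i)=1+\lfloor Jg(i)/p\rfloor\in[J],\qquad i\in[n],
\]
where $g(i)$ is taken in $\{0,\dots,p-1\}$. Since $T$ is constant, there are $J^{\bigo1}$ labellings. For a given labelling, write $P_h=\{i:\ell(i)\leqslant h\}$ for $0\leqslant h\leqslant J$.

The \emph{profile} $\pi$ of a configuration lists its number of small stars of each size. It also lists, for every labelling and every $h$, the last three of the four quantities below. Here $u=h/J$ and $v=1-u$.
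\begin{center}
\begin{tabular}{ll}
Quantity & Typical value\\ \hline
rows in $P_h$ & $un$\\
loose rows in $P_h$ & $uD$\\
small stars that meet $P_h$ & $\sum_{t\leqslant T}\lambda_t(1-v^t)$\\
rows in those stars & $\sum_{t\leqslant T}t\lambda_t(1-v^t)$
\end{tabular}
\end{center}
A labelling is \emph{good} for $\pi$ if, for every $h$, all four quantities are within $n/J$ of their typical values.

\begin{lemma}\label{lem:order}
If a configuration fits $\lambda$, then some labelling is good for its profile.
\end{lemma}
\begin{proof}
Choose $p\in\mathcal Q$ uniformly and then $g$ uniformly. Two distinct rows are congruent modulo at most $\log n$ primes. So any given set of at most $2T$ rows has distinct residues, except with probability $\bigo{J^{-4}}$. When the residues are distinct, the values of $g$ are independent and uniform. Each label then has probability within $1/p\leqslant J^{-5}$ of $1/J$. The joint distribution of the labels of these rows is therefore within $\bigo{J^{-4}}$, in total variation, of the uniform distribution.

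Each quantity in the table is a sum of at most $n$ terms, one for each block. A term lies in $[0,T]$ and depends only on the labels of its block. The typical value is the mean of the sum under independent uniform labels. Subtract from each term its mean under such labels. Two different blocks are disjoint and contain at most $2T$ rows, so the expected product of their centred terms is $\bigo{J^{-4}}$. The mean square deviation of the sum from its typical value is thus $\bigo{n+n^2J^{-4}}$. By Markov's inequality, the deviation exceeds $n/J$ with probability $\bigo{J^{-2}}$. There are $4(J+1)$ quantities, so the labelling is good with probability $1-\bigo{1/J}$.
\end{proof}

Call a profile \emph{admissible} if it lists $\lambda_t$ small stars of each size $t\leqslant T$, lists $D$ loose rows in total, and has a good labelling. Let $W_{\lambda,\pi}$ be the part of the sum in Lemma~\ref{lem:config} that comes from configurations with profile $\pi$. By Lemma~\ref{lem:order}, $W_\lambda$ is the sum of $W_{\lambda,\pi}$ over admissible $\pi$. A profile has $J^{\bigo1}$ entries, each at most $n$, so there are only $2^{o(n)}$ profiles to try.

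Every entry of a profile is a sum of contributions from the blocks. Introduce one \emph{marker} variable for each entry. The \emph{marked weight} of a block is its weight multiplied by the monomial that records its contributions. We write $[\pi]$ for the coefficient of the marker monomial with exponents $\pi$. This coefficient selects the configurations with profile $\pi$, and it can be found by interpolation.

Given an admissible $\pi$, take its first good labelling and renumber the rows in non-decreasing order of label. The first row of a block is its \emph{leader}, so a block meets $P_h$ exactly when its leader lies in $P_h$. Subtracting entries of the table, every configuration with profile $\pi$ satisfies
\begin{align}
\#\{\text{rows in $P_h$ that are not leaders}\}&=n\sum_{t\leqslant T}\rho_t\Big(u-\frac{1-v^t}{t}\Big)+\bigo{n/J},\label{eq:followers}\\
\#\{\text{rows outside $P_h$ whose leader is in $P_h$}\}&=n\sum_{t\leqslant T}\rho_t(v-v^t)+\bigo{n/J}.\label{eq:ahead}
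\end{align}
The exact values of both left sides are determined by $\pi$.

\paragraph{Inclusion--exclusion without the leaders:} Algorithm~A first removes the factor $N(y)$ by finite differences. It then applies inclusion--exclusion for set partitions \citep{BHK09}, but only to the rows that are not leaders.

\begin{lemma}\label{lem:A}
Fix $T\geqslant1$, $0<U\leqslant1$, $L\geqslant0$ and $\xi,\zeta>0$, and let
\[
a(t)=1-U+U\log(1+2^{-L})+\log\Big(1+\frac{2^{-\xi}}{2^\zeta-1}\Big)+
\begin{cases}
L\big(U-\frac{1-(1-U)^t}{t}\big),&t\leqslant T,\\
\zeta+\xi/t,&t>T.
\end{cases}
\]
Then $W_\lambda$ can be computed in time $2^{n\sum_t\rho_ta(t)+o(n)}$ and polynomial space, uniformly in $\lambda$.
\end{lemma}
\begin{proof}
Let $d,e\in\mathbb N^n$ with $|d|=|e|$. With the convention $0^0=1$,
\[
\sum_{y\leqslant d}\;\prod_j\frac{(-1)^{d_j-y_j}}{d_j!}\binom{d_j}{y_j}y_j^{e_j}
\]
equals $1$ if $d=e$. Otherwise it equals $0$, because $e_j<d_j$ for some $j$ and a difference of order $d_j$ annihilates a polynomial of lower degree. Hence $N(e)=\sum_y\gamma(y)\prod_jy_j^{e_j}$ whenever $|e|=D$, where
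\[
\gamma(y)=\sum_{d\geqslant y}N(d)\prod_j\frac{(-1)^{d_j-y_j}}{d_j!}\binom{d_j}{y_j}
=[x^\lambda]\prod_j\sum_{s=y_j}^n\frac{(-1)^{s-y_j}}{s!}\binom{s}{y_j}N_s .
\]
The second expression gives $\gamma(y)$ by interpolation. By the first expression and Lemma~\ref{lem:config}, $\gamma(y)=0$ unless $y$ lies in the set $\mathcal Y$ of vectors with $|y|\leqslant D$ and at most $K$ non-zero entries.

We can now sum over the column of each loose row independently. This gives
\[
W_{\lambda,\pi}=\sum_{y\in\mathcal Y}\gamma(y)\,Z_y,
\]
where $Z_y$ is the total weight of the partitions into small stars and loose rows that have profile $\pi$, and a loose row $i$ now has weight $\sum_jy_jb_{ij}$.

Let $\Pi=P_{\lceil UJ\rceil}$, and let $r$ be the number of non-leaders in $\Pi$, as determined by $\pi$. For $X\subseteq[n]$, let $F_i(X)$ be the total marked weight of the blocks that have leader $i$ and whose other rows all lie in $X$. We claim that
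\begin{equation}\label{eq:ie}
Z_y=[\pi]\sum_{Y:\,|Y\cap\Pi|=r}\;\sum_{X\subseteq Y}(-1)^{|Y\setminus X|}\prod_{i\notin Y}F_i(X).
\end{equation}
Fix $Y$. By inclusion--exclusion, the inner sum enumerates the choices of one block led by each $i\notin Y$ such that the non-leading rows of these blocks have union exactly $Y$. The coefficient $[\pi]$ forces the block sizes to add up to $n$. So there are exactly $|Y|$ non-leading places, each row of $Y$ is used once, and the blocks form a partition. Conversely, a partition with profile $\pi$ appears for exactly one $Y$, namely its set of non-leaders. This proves \eqref{eq:ie}.

Exchange the two sums, and use a variable $\sigma$ to count the rows of $(Y\setminus X)\cap\Pi$. We obtain $Z_y=[\pi]\Psi_y$, where
\begin{equation}\label{eq:psi}
\Psi_y=\sum_{X:\,|X\cap\Pi|\leqslant r}\big[\sigma^{\,r-|X\cap\Pi|}\big]
\prod_{i\in\Pi\setminus X}\big(F_i(X)-\sigma\big)\prod_{i\notin\Pi\cup X}\big(F_i(X)-1\big).
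\end{equation}
For numerical values of the markers, each summand takes polynomial time, since $F_i(X)$ has $\bigo{n^T}$ terms.

By Lemma~\ref{lem:count}(a), there are at most $2^{n-|\Pi|}(1+2^{-L})^{|\Pi|}2^{Lr}$ sets $X$. Here $|\Pi|=Un+o(n)$, and $r$ is given by \eqref{eq:followers} with $u=U+o(1)$. Lemma~\ref{lem:count}(b) with $\theta=\zeta$ and $s=D$ bounds $|\mathcal Y|$. Since
\begin{equation}\label{eq:large}
\xi K+\zeta D=n\sum_{t>T}\rho_t(\zeta+\xi/t),
\end{equation}
the product of the two bounds is $2^{n\sum_t\rho_ta(t)+o(n)}$. The profiles and interpolation points contribute a further factor $2^{o(n)}$. All the sums can be accumulated one term at a time.
\end{proof}

\begin{algorithm}[t]
\caption{The sum $W_\lambda$ in polynomial space}
\begin{algorithmic}[1]
\Require matrix $B$, type $\lambda$, parameters $T$ and $U$
\State $W\gets0$
\For{each admissible profile $\pi$}
\State order the rows by the first good labelling of $\pi$, and find $\Pi$ and $r$
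\For{each $y\in\mathcal Y$}
\State $W\gets W+\gamma(y)\cdot[\pi]\Psi_y$ \Comment{By \eqref{eq:psi} and interpolation}
\EndFor
\EndFor
\State \Return $W$
\end{algorithmic}
\end{algorithm}

\begin{thm}\label{thm:space}
Exact Boson Sampling can be performed in time $\bigo{1.9999^n+mn^2}$ with $\bigo m+\poly(n)$ additional space. The permanent of an $n\times n$ complex matrix can be computed deterministically in $\bigo{1.9999^n}$ operations and polynomial space.
\end{thm}
\begin{proof}
The Appendix gives four parameter sets, with cost functions $a_1,\dots,a_4$, and positive weights $\omega_1,\dots,\omega_4$ of sum $1$, such that
\begin{equation}\label{eq:mixA}
\sum_s\omega_sa_s(t)\leqslant0.99987\qquad\text{for all }t\geqslant1.
\end{equation}
Multiply by $\rho_t$ and sum over $t$. It follows that for every type some $s$ has $\sum_t\rho_ta_s(t)\leqslant0.99987$. Compute $W_\lambda$ with that parameter set and combine the results by \eqref{eq:binet}. This takes $2^{0.99987n+o(n)}$ operations. Since $2^{0.99987}<1.99983$, the subexponential factors and the $n^2$ calls in Lemma~\ref{lem:cc} are absorbed.
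\end{proof}

We now turn to Theorem~\ref{thm:main}.

\paragraph{Sweeping the rows:} Algorithm~B is a dynamic program that passes through the rows in order. After $i$ rows, its state is a pair $(R,y)$. The set $R\subseteq\{i+1,\dots,n\}$ holds the later rows that have already been placed in small stars. During the first half of the sweep, which consists of the rows of $P_{J/2}$, the vector $y$ is the load assigned so far. During the second half it is the load still to be assigned. We start from $(\varnothing,0)$ and must finish at $(\varnothing,0)$.

If the next row $i$ belongs to $R$, we delete it from $R$, with weight $1$. Otherwise we make one of the following moves, weighted by the marked weight of the block it creates.
\begin{enumerate}
\item Choose a small star $I$ with leader $i$ and disjoint from $R$, and add $I\setminus\{i\}$ to $R$.
\item Make $i$ a loose row assigned to some column $j$. In the first half, increase $y_j$ by $1$. In the second half, require $y_j\geqslant1$ and decrease it by $1$.
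\end{enumerate}

\paragraph{Reversing the load:} Between the two halves we must replace the past load $y$ by every possible future load $d$, with weight $\prod_jN_{y_j+d_j}$. The profile fixes the totals $D_1=|y|$ and $D_2=|d|$, and both are within $n/J$ of $D/2$. We discard states with $|y|\neq D_1$ and then replace one coordinate at a time. If we did this in a fixed order, an intermediate vector could have sum as large as $D$. We avoid that by an argument in the style of the cycle lemma \citep{DM47}.

Choose $j_0\in\{0,\dots,n-1\}$ and store it in the state until the reversal is complete. Process the coordinates in the order $j_0+1,\dots,n,1,\dots,j_0$. At coordinate $j$, replace $y_j$ by any $d_j\in\{0,\dots,n\}$, with weight $N_{y_j+d_j}$. If $y'$ is the vector after $k$ replacements, put
\[
\Delta_k=|y'|-D_1-k(D_2-D_1)/n .
\]
We require $\Delta_k\leqslant0$ for all $k$, with strict inequality whenever $(j_0+k)\bmod n<j_0$, and we require $\Delta_n=0$. These conditions can be tested from the current state and the step number.

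\begin{lemma}\label{lem:cycle}
For any $y,d$ with $|y|=D_1$ and $|d|=D_2$, exactly one $j_0$ meets these conditions. For that $j_0$, every intermediate vector $y'$ has $y'\leqslant y+d$ and $|y'|\leqslant\max(D_1,D_2)$.
\end{lemma}
\begin{proof}
Let $S_j=\sum_{l\leqslant j}\big(d_l-y_l-(D_2-D_1)/n\big)$, so that $S_0=S_n=0$. Then $\Delta_k=S_{(j_0+k)\bmod n}-S_{j_0}$. The conditions say precisely that $j_0$ is the least index in $\{0,\dots,n-1\}$ at which $S_j$ is maximal. Each entry of $y'$ is an entry of $y$ or of $d$, and the bound on $|y'|$ follows from $\Delta_k\leqslant0$.
\end{proof}

Finally we prune the states. After $i$ rows, let $h$ be the largest index with $|P_h|\leqslant i$. Put $u=h/J$, $v=1-u$ and $\bar u=\min(u,v)$. A state $(R,y)$, including one reached during the reversal, is \emph{retained} if $y$ has at most $K$ non-zero entries and
\begin{equation}\label{eq:retain}
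|R|\leqslant n\sum_{t\leqslant T}\rho_t(v-v^t)+Cn/J,\qquad |y|\leqslant\bar uD+Cn/J .
\end{equation}
Here $C$ is a sufficiently large constant depending only on $T$.

\begin{algorithm}[t]
\caption{The sum $W_\lambda$ by dynamic programming}
\begin{algorithmic}[1]
\Require matrix $B$, type $\lambda$, cutoff $T$
\State $W\gets0$
\For{each admissible profile $\pi$}
\State order the rows by the first good labelling of $\pi$
\For{each interpolation point for the markers and the $x_t$}
\State start from $(\varnothing,0)$ with value $1$ \Comment{Store only retained states throughout}
\State sweep the rows of $P_{J/2}$ \Comment{$y$ is the past load}
\State reverse the load \Comment{As in Lemma~\ref{lem:cycle}}
\State sweep the remaining rows \Comment{$y$ is the future load}
\State record the value of $(\varnothing,0)$
\EndFor
\State add to $W$ the interpolated coefficient $[\pi][x^\lambda]$
\EndFor
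\State \Return $W$
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{lem:B}
Fix $T\geqslant1$, $\xi,\zeta>0$, and $\kappa,\Gamma$ with
\[
\kappa\geqslant\frac{2^{1-\xi}}{(4^\zeta-1)\ln2},\qquad \Gamma>\kappa/2 .
\]
For $0<v\leqslant1$ let
\[
\alpha(v)=\Gamma-\kappa\min(v,1-v),\qquad L(v)=\max\big\{0,\,-\log(2^{\alpha(v)/v}-1)\big\},
\]
and let $L(0)=0$. Define
\[
c(t)=\Gamma+\begin{cases}\displaystyle\max_{0\leqslant v\leqslant1}\,(v-v^t)L(v),&t\leqslant T,\\ \zeta+\xi/t,&t>T.\end{cases}
\]
Then Algorithm~B computes $W_\lambda$ in time $2^{n\sum_t\rho_tc(t)+o(n)}$, uniformly in $\lambda$.
\end{lemma}
\begin{proof}
We first prove correctness. A complete path through the dynamic program determines a configuration. The weight of the path is the marked weight of that configuration multiplied by $\prod_jN_{e_j}$, where $e$ is its load. Conversely, a configuration with profile $\pi$ determines every move of the sweep, and by Lemma~\ref{lem:cycle} it determines exactly one passage through the reversal. Without pruning, the coefficient $[\pi][x^\lambda]$ of the output would therefore be $W_{\lambda,\pi}$.

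It remains to show that pruning removes no path with profile $\pi$ and $N(e)\neq0$. Along such a path $y\leqslant e$, so $y$ has at most $K$ non-zero entries by Lemma~\ref{lem:config}. The labelling is good, so at most $3n/J$ rows have any one label. Each row of $R$ either has label $h+1$, or lies outside $P_{h+1}$ and has its leader in $P_{h+1}$. Equation \eqref{eq:ahead} at $h+1$ now gives the first bound in \eqref{eq:retain}, because $v-v^t$ changes by at most $T/J$ between consecutive labels. For the second bound, the past load has sum $uD+\bigo{n/J}$ and the future load has sum $vD+\bigo{n/J}$. Lemma~\ref{lem:cycle} covers the steps of the reversal.

We next count the retained states at one step. The set $R$ is chosen from at most $vn+n/J$ rows. The function $L$ is bounded, since $\alpha(v)\geqslant\Gamma-\kappa/2>0$, and its definition gives $v\log(1+2^{-L(v)})\leqslant\alpha(v)$. By Lemma~\ref{lem:count}(a), the logarithm of the number of choices of $R$ is at most
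\begin{equation}\label{eq:countR}
n(\Gamma-\kappa\bar u)+n\sum_{t\leqslant T}\rho_t(v-v^t)L(v)+o(n).
\end{equation}
For $y$, suppose that $\bar u>0$ and apply Lemma~\ref{lem:count}(b) with $s=\bar uD$ and $\theta=\zeta/\bar u$. Since $2\bar u\leqslant1$, convexity gives $2^{\zeta/\bar u}-1\geqslant(4^\zeta-1)/(2\bar u)$. Hence
\[
\log\Big(1+\frac{2^{-\xi}}{2^{\zeta/\bar u}-1}\Big)\leqslant\frac{2^{1-\xi}\,\bar u}{(4^\zeta-1)\ln2}\leqslant\kappa\bar u .
\]
By Lemma~\ref{lem:count}(c) and \eqref{eq:large}, the logarithm of the number of choices of $y$ is at most
\begin{equation}\label{eq:county}
n\kappa\bar u+n\sum_{t>T}\rho_t(\zeta+\xi/t)+o(n).
\end{equation}
When $\bar u=0$ this follows from Lemma~\ref{lem:count}(c) alone. The sum of \eqref{eq:countR} and \eqref{eq:county} is at most $n\sum_t\rho_tc(t)+o(n)$.

There are $2n$ steps and at most $n$ values of $j_0$. Each state has $\bigo{n^T}$ moves, and states can be stored and retrieved in polynomial time. The profiles and interpolation points contribute a further factor $2^{o(n)}$.
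\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The Appendix gives six parameter sets for Lemma~\ref{lem:B}, with cost functions $c_1,\dots,c_6$, and positive weights $\omega_1,\dots,\omega_6$ of sum $1$, such that
\begin{equation}\label{eq:mixB}
\sum_s\omega_sc_s(t)\leqslant0.955\qquad\text{for all }t\geqslant1.
\end{equation}
Averaging over $t$ with the weights $\rho_t$ shows that for every type some $s$ has $\sum_t\rho_tc_s(t)\leqslant0.955$. We compute $W_\lambda$ by Algorithm~B with that parameter set. By \eqref{eq:binet}, the permanent then takes $2^{0.955n+o(n)}$ operations. Since $2^{0.955}<1.939$, even $n^2$ permanents of order at most $n$ take $\bigo{1.94^n}$ operations. Lemma~\ref{lem:cc} gives the sampler.
\end{proof}

\paragraph{Remarks:} The choice of parameter set in each theorem involves only finitely many real constants. There is enough slack in the exponents to round these up to rationals. The algorithms use the entries of $B$ only in additions and multiplications, so the bounds for the permanent hold over any field of characteristic zero.

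We do not claim that either base is optimal. In Lemma~\ref{lem:B} the saving for small stars and the cost of large stars both tend to zero with the star size, but neither is negligible for stars of about ten rows. A subexponential sampler would appear to need a different treatment of these.

\section*{Appendix}

Inequalities \eqref{eq:mixA} and \eqref{eq:mixB} concern infinitely many $t$. Convexity in $\tau=1/t$ reduces each to a short table. All tabulated costs are upper bounds.

\paragraph{Parameters for Algorithm A:} We use the following four sets.
\begin{center}
\begin{tabular}{c|ccccc|c}
$s$&$T$&$U$&$L$&$\xi$&$\zeta$&$\omega_s$\\ \hline
1&1&1&20&6&0.15&0.0008\\
2&11&0.6&1.75&10&0.05&0.0018\\
3&100&0.12&1.5&16&0.008&0.0130\\
4&$10^6$&0.005&0.6&40&0.0001&0.9844
\end{tabular}
\end{center}
The function $\tau\big(1-(1-U)^{1/\tau}\big)$ is concave, being the perspective of the concave function $x\mapsto1-(1-U)^x$. So $a_s$ is convex in $\tau$ for $t\leqslant T$, and it is affine in $\tau$ for $t>T$. On each of the ranges $[2,11]$, $[12,100]$ and $[101,10^6]$, the left side of \eqref{eq:mixA} is therefore largest at an endpoint. For every $s$ we also have $a_s(1)\leqslant a_s(2)$, and $a_s(t)\leqslant a_s(10^6)$ when $t>10^6$. The endpoint values are as follows, and they prove \eqref{eq:mixA}.
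\begin{center}
\begin{tabular}{c|cccc|c}
$t$&$a_1$&$a_2$&$a_3$&$a_4$&$\sum_s\omega_sa_s$\\ \hline
2&3.343&0.980&0.9472&0.998663&0.99984\\
11&0.888&1.556&1.0135&0.998729&0.99984\\
12&0.843&1.549&1.0184&0.998737&0.99986\\
100&0.403&0.815&1.1014&0.999290&0.99981\\
101&0.402&0.814&1.1028&0.999296&0.99984\\
$10^6$&0.343&0.715&0.9444&1.001655&0.99987
\end{tabular}
\end{center}

\paragraph{Parameters for Algorithm B:} We use the following six sets. Each meets the two conditions of Lemma~\ref{lem:B}.
\begin{center}
\begin{tabular}{c|ccccc|c}
$s$&$T$&$\Gamma$&$\kappa$&$\xi$&$\zeta$&$\omega_s$\\ \hline
1&2&0.175&0.344&4.8&0.19&0.075\\
2&5&0.26&0.208&6.4&0.11&0.040\\
3&9&0.44&0.158&7.6&0.065&0.040\\
4&16&0.61&0.131&8.6&0.04&0.055\\
5&29&0.75&0.101&10&0.02&0.080\\
6&60&0.85&0.045&12.5&0.008&0.710
\end{tabular}
\end{center}
For fixed $0<v<1$, the function $v^{1/\tau}$ is concave in $\tau$ where $t\ln(1/v)\leqslant2$ and convex elsewhere. Replace its convex part by the tangent at the point of inflection, and define
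\[
E(t,v)=\begin{cases}
v^t,&t\ln(1/v)\leqslant2,\\[2pt]
\mathrm e^{-2}\Big(\dfrac{4}{t\ln(1/v)}-1\Big),&t\ln(1/v)>2.
\end{cases}
\]
Then $E(t,v)\leqslant v^t$, and $E$ is concave in $\tau$ and decreasing in $t$. Let $\bar c_s$ be $c_s$ with $v^t$ replaced by $E(t,v)$, so that $c_s\leqslant\bar c_s$.

For $t\leqslant T$, the function $\bar c_s$ is a maximum of convex functions of $\tau$, so it is convex in $\tau$. It is also non-decreasing in $t$ there. For $t>T$ it is affine in $\tau$ and decreasing in $t$. It therefore suffices to check \eqref{eq:mixB} for $\bar c_s$ at $t=2$, at $t=61$, and at the endpoints of the ranges $[3,5]$, $[6,9]$, $[10,16]$, $[17,29]$ and $[30,60]$.

An entry with $t\leqslant T$ requires the maximum of $(v-E(t,v))L(v)$ over $v$. In each case the product is non-decreasing on $[0,\frac12]$. For $s=1$ the maximum is at $v=\frac12$, where both factors are largest. For $s\geqslant2$, both factors are concave on the part of $[\frac12,1]$ where they are positive, so the product is log-concave and has a single peak. The approximate position of the peak is shown in brackets.
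\begin{center}\small
\begin{tabular}{c|llllll|c}
$t$&$\bar c_1$&$\bar c_2$&$\bar c_3$&$\bar c_4$&$\bar c_5$&$\bar c_6$&$\sum_s\omega_s\bar c_s$\\ \hline
2&2.153 \at{.50}&0.781 \at{.55}&0.667 \at{.69}&0.708 \at{.78}&0.788 \at{.86}&0.863 \at{.92}&0.9342\\
3&1.965&1.085 \at{.61}&0.826 \at{.72}&0.785 \at{.80}&0.820 \at{.87}&0.874 \at{.92}&0.9532\\
5&1.325&1.438 \at{.69}&1.036 \at{.76}&0.899 \at{.82}&0.872 \at{.88}&0.894 \at{.93}&0.9523\\
6&1.165&1.437&1.111 \at{.78}&0.943 \at{.83}&0.894 \at{.88}&0.903 \at{.93}&0.9539\\
9&0.899&1.082&1.267 \at{.81}&1.040 \at{.85}&0.947 \at{.89}&0.927 \at{.93}&0.9526\\
10&0.845&1.010&1.265&1.065 \at{.86}&0.961 \at{.90}&0.934 \at{.93}&0.9530\\
16&0.665&0.770&0.980&1.171 \at{.89}&1.026 \at{.91}&0.967 \at{.94}&0.9530\\
17&0.648&0.747&0.953&1.156&1.035 \at{.91}&0.972 \at{.94}&0.9531\\
29&0.531&0.591&0.768&0.947&1.103 \at{.93}&1.013 \at{.95}&0.9538\\
30&0.525&0.584&0.759&0.937&1.104&1.016 \at{.95}&0.9544\\
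60&0.445&0.477&0.632&0.794&0.937&1.065 \at{.96}&0.9526\\
61&0.444&0.475&0.630&0.791&0.934&1.063&0.9505
\end{tabular}
\end{center}
Every entry of the last column is below $0.955$, which proves \eqref{eq:mixB}.

\end{document}
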